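# Superpolynomial lower bounds for matrix factorizations, and the Buchweitz–Greuel–Schreyer bound for Ulrich bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clifford modules have exponential size. Buchweitz, Greuel and Schreyer conjectured that the same holds for matrix factorizations of every isolated hypersurface singularity. The known general bounds are linear. Over any field we prove the lower bound $e^{\sqrt n-O(\log n)}$ in $n$ variables, both for matrix factorizations and for ranks of maximal Cohen–Macaulay modules. The same bound holds in Halperin's toral rank problem. For smooth projective hypersurfaces of fixed degree we obtain an exponential bound. For Ulrich bundles we prove the conjectured bound exactly, in every degree and characteristic.

## 1. Introduction

A graded Clifford module for a quadratic form $q$ is a pair of square matrices of linear forms with $\sigma\tau=\tau\sigma=q$. Karoubi uses this description to construct his invariants of quadratic forms [Ka, §3]. If $q$ is nondegenerate in $n$ variables, the matrices have size at least $2^{\lfloor (n-1)/2\rfloor}$. A basic question is whether this persists beyond quadratic forms.

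**Conjecture** [BGS]. *Let $S$ be a regular local ring of dimension $n\ge3$, and let $S/(f)$ be an isolated singularity. A nontrivial matrix factorization of $f$ has size at least $2^{\lfloor (n-1)/2\rfloor}$. A nonfree maximal Cohen–Macaulay $S/(f)$-module has rank at least $2^{\lfloor (n-3)/2\rfloor}$.*

In particular, the second bound should hold for nonsplit arithmetically Cohen–Macaulay (ACM) bundles on smooth hypersurfaces in $\mathbb P^{n-1}$.

### Previous results

To my knowledge, the state of the art is as follows.

- **General case.** Only linear bounds are known. Bruns [Br] proved that the rank is at least $(n-2)/2$. The conjecture holds for quadrics, in some cases of small rank (see [RT]), and for generic sums of products [Er2].
- **K-theory.** Adams operations extend from Clifford modules to matrix factorizations [BMTW], and divisibility theorems give exponential bounds when suitable characters are nonzero [Po]. These methods give no bound when the class vanishes.
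- **Ulrich bundles.** This case is singled out in [BES]. A linear bound is proved in [LRT]. The recent preprint [KU] proves divisibility theorems which give the conjectured bound for even degree in characteristic zero.
- **Complexes, the case $f=0$.** Walker [Wa] proved the total rank bound $2^n$ for resolutions in characteristic different from two. VandeBogert [VB] proved it for complexes in characteristic two. It fails for complexes in all other characteristics [IW]. For Halperin's toral rank conjecture, which also predicts $2^n$, the general bounds are linear [Am]; see also [Zo].

### New results

Let $(S,\mathfrak m)$ be a regular local ring of dimension $n\ge2$ containing a field. A *matrix factorization* of $f\in S$ of size $r\ge1$ is a pair of $r\times r$ matrices with $\varphi\psi=\psi\varphi=f\cdot 1$. We allow $f=0$.

Call the factorization *isolated* if its entries lie in $\mathfrak m$ and it is contractible at every prime other than $\mathfrak m$. Over an isolated hypersurface singularity, every nonzero maximal Cohen–Macaulay module without free summands is the cokernel of an isolated factorization [Ei]. Put

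$$b(n)=\sqrt{2/n}\,\sinh\big(n\operatorname{arsinh}(n^{-1/2})\big)\ \sim\ \frac{e^{\sqrt n}}{\sqrt{2n}}.$$

**Theorem A.** *Let $(\varphi,\psi)$ be an isolated matrix factorization of size $r$.*

1. *We have $2r\ge b(n)$.*
2. *If $f\ne0$ and $n\ge3$, the $S/(f)$-module $\operatorname{coker}\varphi$ has rank at least $c\,n^{-4}e^{\sqrt n}$, where $c>0$ is an absolute constant.*

**Corollary.**

1. *A nonsplit ACM bundle on a smooth hypersurface of any degree in $\mathbb P^{n-1}$, $n\ge3$, has rank at least $c\,n^{-4}e^{\sqrt n}$.*
2. *A bounded complex of finite free $S$-modules with nonzero homology of finite length has total rank at least $b(n)$.*
3. *Let $G=(S^1)^n$, and let $X$ be a nonempty finite $G$-CW complex with finite stabilizers. Then $\dim_{\mathbb Q}H^*(X;\mathbb Q)\ge b(n)$.*

**Theorem B.** *Suppose $f$ has multiplicity $d\ge2$ and smooth projectivized tangent cone. Every isolated factorization of $f$ has size*

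$$r\ \ge\ (2d\sqrt n)^{-1/2}\,e^{(n-1)/(4d)}.$$

*Hence a nonsplit ACM bundle on a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}$, $n\ge 3$, has rank at least $(2d^3\sqrt n)^{-1/2}e^{(n-1)/(4d)}$.*

**Theorem C.** *Over any field, a nonzero Ulrich bundle on a smooth hypersurface of dimension $\nu\ge1$ and degree $d\ge2$ has rank at least $2^{\lfloor(\nu-1)/2\rfloor}$.*

Theorem C is the conjectured bound, and spinor bundles attain it. We do not prove the full Buchweitz–Greuel–Schreyer conjecture or Halperin's conjecture.

### Method

The identity of a factorization is nonzero even when its K-theory class vanishes. We tensor it with sections of a supernatural bundle on a blow-up. The resulting cohomology classes die once poles of bounded order are allowed. A small factorization does not have enough cohomology to kill them all, and Chebyshev polynomials make this quantitative.

Supernatural bundles and their pairing with complexes come from Boij–Söderberg theory [ES, EE], which Erman [Er1] applied to rank problems. Frobenius is used to extend that theory in [IMW]. Our choice of blow-up is inspired by the orthogonality of Fujita approximations [BDPP].

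## 2. Preliminaries

After completing and extending the residue field, we may assume that $S=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed. We write $\ell$ for length.

View a factorization as a $\mathbb Z/2$-graded free module $F$ with an odd endomorphism $\delta$ such that $\delta^2=f$. Then $E=\operatorname{End}_S(F)$ is a $\mathbb Z/2$-graded differential algebra, with differential the graded commutator $\partial=[\delta,-]$. Both $E_0$ and $E_1$ have rank $2r^2$. For a commutative $S$-algebra $R$ put

$$\operatorname{ann}_R=\{g\in R: g\cdot1\in\partial(E\otimes_S R)\}.$$

This ideal commutes with flat base change. For an isolated factorization, $\operatorname{ann}_S$ is $\mathfrak m$-primary.

Suppose $F$ is isolated, $f\neq0$ and $n\ge3$. Then $\operatorname{coker}\varphi$ is locally free on the punctured spectrum of $S/(f)$, which is connected. Its rank $\kappa$ is characterized by $\det\varphi=uf^\kappa$ with $u$ a unit.

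For a bounded complex $C$ of $S$-modules, we grade $C\otimes_S E$ modulo $2$. Its homology depends functorially on $C\in D^b(S)$, and triangles give long exact sequences.

**Lemma 2.1** [ES]. *Let $z_1<\dots<z_\nu$ be integers and $P(x)=\prod_i(z_i-x)$. Over any field there is a vector bundle $\mathcal G$ on $\mathbb P^\nu$ with the following property. For every $j\in\mathbb Z$, the cohomology of $\mathcal G(-j)$ has dimension $|P(j)|$ and lies in degree $\#\{i:z_i<j\}$.*

*Proof.* Push $\mathcal O(z_1-1,\dots,z_\nu-1)$ forward along the finite flat map $(\mathbb P^1)^\nu\to\mathbb P^\nu$ that multiplies binary linear forms. Apply the Künneth formula. ∎

We call $\mathcal G$ the *supernatural bundle with roots $z_i$*. For a polynomial $P$ put $\|P\|_L=\sum_{j=1}^L|P(j)|$.

**Lemma 2.2.** *Let $L\ge n$, and let $\lambda$ be a linear functional on real polynomials of degree less than $n$. The maximum of $|\lambda(P)|/\|P\|_L$ is attained at some $P=\prod_{i=1}^{n-1}(z_i-x)$ with integers $1\le z_1<\dots<z_{n-1}\le L$.*

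*Proof.* The maximum is attained at an extreme point $P$ of the unit ball. Suppose $P$ vanishes at fewer than $n-1$ of the points $1,\dots,L$. Then some $Q\ne0$ of degree less than $n$ vanishes at those points and satisfies $\sum_{j=1}^L\operatorname{sgn}(P(j))Q(j)=0$. Thus $\|P\pm\varepsilon Q\|_L=\|P\|_L$ for small $\varepsilon$, contradicting extremality. ∎

## 3. The basic inequality

Let $J=(y_1,\dots,y_n)$ be a parameter ideal. Let $k_0$ be the prime field, $A=k_0[y_1,\dots,y_n]$ and $\mathbb P=\operatorname{Proj}A$. The map $A\to S$ is flat, and it multiplies lengths of finite-length graded modules by $\ell(S/J)$.

Let $B$ be the blow-up of $J$. It maps to $\mathbb P$, and we use the same symbol for a bundle on $\mathbb P$ and its pullback. Thus $\mathcal O_B(1)=J\mathcal O_B$ is the ideal of the exceptional divisor $Z=\mathbb P\times\operatorname{Spec}S/J$. Flat base change from the blow-up of the origin in $\operatorname{Spec}A$ gives

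$$R\Gamma(B,\mathcal O_B)=S,\qquad H^0(B,\mathcal G)=\Big(\bigoplus_{j\ge0}H^0(\mathbb P,\mathcal G(j))\Big)\otimes_AS. \tag{1}$$

For a coherent sheaf $\mathcal F$ on $B$, set

$$\mathbb H(\mathcal F)=H_0\big(R\Gamma(B,\mathcal F)\otimes E\big).$$

Let $W(\mathcal F)\subset\mathbb H(\mathcal F)$ be the submodule of classes $s\otimes1$ with $s\in H^0(B,\mathcal F)$.

We say that *the unit dies at order $L$* if $1\otimes1=0$ in $\mathbb H(\mathcal O_B(-L))$, where we use the inclusion $\mathcal O_B\subset\mathcal O_B(-L)$. This implies $J^L\subset\operatorname{ann}_S$, because each element of $J^L$ defines a map $\mathcal O_B(-L)\to\mathcal O_B$.

**Proposition 3.1.** *Suppose the unit dies at order $L$. Let $\mathcal G$ be a supernatural bundle on $\mathbb P$ with polynomial $P$. Then*

$$\ell\,W(\mathcal G)\le \ell\,H_0(E/JE)\cdot\|P\|_L.$$

*Proof.* A section $s$ defines a map $\mathcal O_B(-L)\to\mathcal G(-L)$, so $s\otimes1$ vanishes in $\mathbb H(\mathcal G(-L))$. Hence $W(\mathcal G)$ lies in the image of

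$$H_1\big(R\Gamma(B,\mathcal G(-L)/\mathcal G)\otimes E\big).$$

The sheaf $\mathcal G(-L)/\mathcal G$ has a filtration with quotients $\mathcal G(-j)|_Z$ for $1\le j\le L$. The complex $R\Gamma(Z,\mathcal G(-j))$ is a shift of $(S/J)^{|P(j)|}$. Finally, $H_0(E/JE)$ and $H_1(E/JE)$ have equal length, since $E_0$ and $E_1$ have equal rank. ∎

The next lemma is the usual cup-length argument.

**Lemma 3.2.** *Let $Y$ be an integral scheme, projective and birational over $\operatorname{Spec}S$. Let $\mathcal I\subset\mathcal O_Y$ be an invertible ideal with $\mathcal I_\xi\subset\operatorname{ann}_{\mathcal O_{Y,\xi}}$ for all $\xi\in Y$. Then $1\otimes1=0$ in $H_0(R\Gamma(Y,\mathcal I^{-n})\otimes E)$.*

*Proof.* The closed fibre has dimension at most $n-1$. Choose $n$ sections of ample line bundles with no common zero on it. By properness they have no common zero on $Y$, so $Y$ is covered by $n$ affine opens $Y_i$. The hypothesis gives $h_i\in\Gamma(Y_i,\mathcal I^{-1})\otimes E_1$ with $\partial h_i=1$.

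Consider the differential algebra $\bigoplus_{m\ge0}\check C(\mathcal I^{-m})\otimes E$ of ordered Čech cochains for this cover. In the summand $m=1$, subtract the total differential of $(h_i)$ from $1\otimes1$. The result has Čech degree $1$. Its $n$th power has Čech degree $n$ and is therefore zero. That power represents $1\otimes1$ in the summand $m=n$. ∎

### Proof of Theorem B

Take $J=\mathfrak m$. Differentiating $\delta^2=f$ shows that the partial derivatives of $f$ lie in $\operatorname{ann}_S$. So does $f=[\delta,h]$, where $h$ is one of the two blocks of $\delta$. Since the projectivized tangent cone is smooth, these elements generate an ideal containing $\mathcal O_B(d)$ at each point of $Z$, and hence everywhere on $B$. By Lemma 3.2, the unit dies at order $L=nd$.

Let $\mathcal G$ have positive roots. The differential $\partial$ vanishes on $Z$, so restriction maps $W(\mathcal G)$ onto $H^0(Z,\mathcal G)$, which has dimension $P(0)$. Proposition 3.1 gives

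$$|P(0)|\le2r^2\|P\|_L .$$

By Lemma 2.2 this holds for every real polynomial of degree at most $m=n-1$.

Take the discrete Chebyshev polynomial $P(x)=m!\,\Delta^m\big[\binom{x-1}{m}\binom{x-1-L}{m}\big]$, where $\Delta$ is the forward difference. It satisfies

$$|P(0)|=\prod_{i=1}^m(L+i),\qquad \sum_{j=1}^LP(j)^2=\frac{L}{2m+1}\prod_{i=1}^m(L^2-i^2).$$

The first formula holds because only one term of the difference is nonzero at $0$. The second is in [Sz, §2.8]. By Cauchy–Schwarz and $\log\frac{L+i}{L-i}\ge\frac{2i}L$,

$$2r^2\ge\frac{\sqrt{2m+1}}{L}\prod_{i=1}^m\Big(\frac{L+i}{L-i}\Big)^{1/2}\ge\frac{e^{(n-1)/(2d)}}{d\sqrt n}.$$

The module of twisted sections of a nonsplit ACM bundle is a nonfree maximal Cohen–Macaulay module over the cone. Localize at the vertex and discard free summands to obtain an isolated factorization. Comparing orders in $\det\varphi=uf^\kappa$ gives $d\kappa\ge r$. ∎

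## 4. Choosing the blow-up

To remove the dependence on $d$, we adapt $J$ to the factorization. In this section $k$ has characteristic $p>0$, the factorization $F$ is isolated, and $q$ denotes a power of $p$.

Frobenius pullback is exact over $S$ and multiplies lengths by $q^n$. The pullback $F^{[q]}$ is an isolated factorization of $f^q$. It has the same size as $F$ and, when defined, the same rank $\kappa$.

We use two published theorems.

- **Volume equals multiplicity** ([Mu], [Cu, Theorem 6.5]). If $I_m$ are $\mathfrak m$-primary ideals with $I_mI_{m'}\subset I_{m+m'}$, then the limits $\lim n!\,\ell(S/I_m)/m^n$ and $\lim e(I_m)/m^n$ exist and are equal. Here $e(-)$ is Hilbert–Samuel multiplicity.
- **Regular rings of characteristic $p$ are derived splinters** [Bh]. For every proper surjective map $Y\to\operatorname{Spec}S$, the map $S\to R\Gamma(Y,\mathcal O_Y)$ has a retraction in the derived category.

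**Proposition 4.1.** *Fix an integer $t\ge n$ and put $L=nt+n-1$. Let $P\ne0$ be a real polynomial of degree less than $n$, and let $\varepsilon>0$. After replacing $F$ by a Frobenius pullback, there is a parameter ideal $J$ such that $J^L\subset\operatorname{ann}_S$ and*

$$\frac{\ell\,H_0(E/JE)}{\ell(S/J)}\ \ge\ \frac{\big|\sum_{j=0}^{t-n}P(-j)\big|}{\|P\|_L}-\varepsilon .$$

*Proof.* By Lemma 2.2 we may assume that $P$ is the polynomial of a supernatural bundle $\mathcal G$ on $\mathbb P^{n-1}_{\mathbb F_p}$ with positive roots. Fix an injection

$$\iota:\mathcal G\to\mathcal O(Ct)^{N}$$

with $C,N\ge1$, and fix $\eta>0$. These choices are made before $J$.

**Step 1: the ideal $J$.** Let $V$ range over the valuation rings of $\operatorname{Frac}S$ containing $S$. Define

$$I_m=S\cap\bigcap_V(\operatorname{ann}_V)^m .$$

Then $I_mI_{m'}\subset I_{m+m'}$ and $(\operatorname{ann}_S)^m\subset I_m\subset\mathfrak m^m$. The last inclusion comes from the order valuation, since $\delta\equiv0\bmod\mathfrak m$. Therefore

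$$v=\lim_m n!\,\ell(S/I_m)/m^n$$

is finite and positive.

Frobenius is flat on a valuation ring, where Frobenius powers and ordinary powers of ideals agree. So replacing $F$ by $F^{[q]}$ replaces $I_m$ by $I_{qm}$, and $v$ by $q^nv$.

Let $J$ be a minimal reduction of $I_{\lceil q/t\rceil}$. Then $J^t\subset I_q$. Since volume equals multiplicity,

$$\ell(S/J)=e(J)=(1+o(1))\,v\,q^n/t^n\qquad(q\to\infty).$$

Take $q$ large, replace $F$ by $F^{[q]}$, and update $I_m$ and $v$. We now have

$$J^t\subset I_1,\qquad v\ge(1-\eta)\,t^ne(J). \tag{2}$$

**Step 2: the unit dies at order $L$.** For each $V$, choose $i$ with $JV=y_iV$. By (2), $y_i^t=\partial h$ for some $h\in E\otimes V$. Let $\Xi_V\subset V$ be the finite set consisting of the entries of $h$ and the ratios $y_j/y_i$.

The Zariski–Riemann space is quasi-compact. So there are finitely many of these sets such that every valuation ring containing $S$ contains one of them. Their elements define a rational map $B\dashrightarrow\prod\mathbb P^1$. Let $\pi:Y\to B$ be the closure of its graph.

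Let $\xi\in Y$, and choose a valuation ring dominating $\mathcal O_{Y,\xi}$. It contains one of the chosen sets $\Xi$. For nonzero $z\in\Xi$, one of $z,z^{-1}$ lies in $\mathcal O_{Y,\xi}$, and domination then forces $z\in\mathcal O_{Y,\xi}$. Thus Lemma 3.2 applies to $\mathcal I=J^t\mathcal O_Y$, and

$$1\otimes1=0\quad\text{in }H_0\big(R\Gamma(Y,\pi^*\mathcal O_B(-nt))\otimes E\big). \tag{3}$$

The relative dualizing complex of the blow-up $B\to\operatorname{Spec}S$ of a regular sequence is $\mathcal O_B((n-1)Z)=\mathcal O_B(1-n)$. By Grothendieck duality, a retraction $R\Gamma(Y,\mathcal O_Y)\to S$ gives a map

$$R\pi_*\mathcal O_Y\to\mathcal O_B(1-n).$$

This map is the identity at the generic point. Its composite with $\mathcal O_B\to R\pi_*\mathcal O_Y$ is therefore the natural inclusion. Twist it by $\mathcal O_B(-nt)$ and apply it to (3). We find that the unit dies at order $L$. In particular $J^L\subset\operatorname{ann}_S$.

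**Step 3: many sections survive.** Put $D=C+1$. Through $\mathcal O_B(Ct)\subset\mathcal O_B$, the map $\iota$ sends $H^0(B,\mathcal G)$ into $S^N$. By (1), its image is $GS$, where

$$G=\iota\Big(\bigoplus_{j\ge0}H^0(\mathbb P,\mathcal G(j))\Big)\subset A^N,\qquad \dim G_{Ct+j}=P(-j)\quad(j\ge0).$$

Suppose $s\otimes1=0$ in $\mathbb H(\mathcal G)$. Pulling back along $\operatorname{Spec}V\to B$ gives $s\in\operatorname{ann}_V\cdot\mathcal G_V$. Hence the coordinates of $\iota(s)$ lie in $\operatorname{ann}_V\cdot J^{Ct}\subset(\operatorname{ann}_V)^{D}$ for every $V$, that is, in $I_D$. It follows that $W(\mathcal G)$ surjects onto the image of $GS$ in $(S/I_D)^N$.

Apply Frobenius, with a new exponent $q$. Let $G^{[q]}\subset A^N$ be generated by the coordinatewise $q$th powers $g^{[q]}$ of elements of $G$. Since $I_D^{[q]}\subset I_{Dq}$ and $J^{Dtq}\subset I_{Dq}$,

$$q^n\,\ell\,W(\mathcal G)\ \ge\ \ell\operatorname{im}\big(G^{[q]}S\to(S/J^{Dtq})^N\big)-N\,\ell(I_{Dq}/J^{Dtq}). \tag{4}$$

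The ring $A$ is free over its subring of $q$th powers, with basis $y^\alpha$, $0\le\alpha_i<q$. Let $g$ run through bases of $G_{Ct+j}$ for $0\le j\le t-n$. The elements $y^\alpha g^{[q]}$ are linearly independent and have degree less than $Dtq$. By flatness of $A\to S$, the first term on the right of (4) is at least

$$e(J)\,q^n\sum_{j=0}^{t-n}P(-j).$$

For the second term, (2) gives

$$\lim_{q\to\infty}q^{-n}\ell(I_{Dq}/J^{Dtq})=\frac{D^n(t^ne(J)-v)}{n!}\le\eta\,e(J)\frac{(Dt)^n}{n!}.$$

Therefore

$$\frac{\ell\,W(\mathcal G)}{e(J)}\ge\sum_{j=0}^{t-n}P(-j)-\eta N\frac{(Dt)^n}{n!}.$$

The numbers $N,D,t$ do not depend on $\eta$. Taking $\eta$ small and applying Proposition 3.1 completes the proof. ∎

## 5. Proof of Theorem A

### Reduction to positive characteristic

Suppose $k$ has characteristic zero. An isolated factorization gives a solution in $k[[x]]$ of the matrix equations

$$\delta=\sum_i x_i\delta_i,\qquad \delta^2=f,\qquad [\delta,h_i]=x_i^M\quad(1\le i\le n)$$

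for some $M$. The unknowns are $f$ and the entries of the odd matrices $\delta_i,h_i$. For part (2), add the equations $\det\varphi=uf^\kappa$ and $uu'=1$. All these equations have coefficients in $\mathbb Z[x]$.

By Artin approximation [Ar], there is a solution in the henselization of $k[x]_{(x)}$ agreeing with the given one to any prescribed order. In particular we can keep $f\neq0$ in part (2).

This solution lies in a pointed étale neighbourhood of the origin, which is defined over a finitely generated subring $\Omega\subset k$. Its Taylor coefficients then lie in $\Omega$. In part (2), invert a nonzero coefficient of $f$. Reducing modulo a maximal ideal of $\Omega$ gives an isolated factorization in positive characteristic with the same $r$ and $\kappa$. We may therefore use Proposition 4.1.

### Part (1)

Let $T_m$ and $U_m$ be the Chebyshev polynomials of the first and second kind. We have $\ell\,H_0(E/JE)\le2r^2\ell(S/J)$. Apply Proposition 4.1 to $P(x)=U_{n-1}(1-2x/(nt))$. Letting $\varepsilon\to0$ and $t\to\infty$ gives

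$$2r^2\ge\frac{\int_1^{1+2/n}U_{n-1}(x)\,dx}{\int_{-1}^1|U_{n-1}(x)|\,dx}=\frac{T_n(1+2/n)-1}{2n}.$$

Since $T_m(1+2x)=\cosh(2m\operatorname{arsinh}\sqrt x)$ for $x\ge0$, this says that $2r\ge b(n)$. ∎

### Part (2)

The size $r$ is not bounded in terms of $\kappa$, so we need a further estimate.

**Lemma 5.1.** *Suppose $f\ne0$ and $n\ge3$. If $J$ is a parameter ideal with $J^L\subset\operatorname{ann}_S$, then*

$$\ell\,H_0(E/JE)\le12L^2\kappa^2\,\ell(S/J).$$

*Proof.* We first deform $f$ without changing $E/JE$ or $\kappa$.

Put $g=y_1^L$ and choose $h$ with $[\delta,h]=g$. Then $h^2$ commutes with $\delta$. Let $w\in zS[h^2][[z]]$ solve $w+h^2w^2=z$, and set $\delta_z=\delta+gwh$. Then

$$\delta_z^2=f+g^2z,\qquad[\delta_z,h]=g(1+2wh^2).$$

The operator $1+2wh^2$ is invertible and commutes with $\delta_z$. So $g$ is a boundary for $[\delta_z,-]$.

If $g'=[\delta,h']\in\operatorname{ann}_S$, then $[\delta_z,h']=g'+ga$ for an even operator $a$. Since $ga$ is a cycle, so is $a$, and then $ga$ is a boundary. Thus every element of $\operatorname{ann}_S$ remains a boundary.

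The deformed cokernel is therefore locally free on $\operatorname{Spec}S[[z]]/(f+g^2z)$ outside the closed set defined by $\mathfrak m$. That set has codimension $n-1\ge2$ in a Cohen–Macaulay local scheme. Its complement is connected by Hartshorne's connectedness theorem. Setting $z=0$ shows that the rank there is $\kappa$.

Now substitute $z=\lambda g$ with $\lambda\in k$. We obtain a factorization of $f+\lambda g^3$ with the same reduction modulo $J$ and the same rank, and $J^L$ still lies in its annihilator.

On the Cohen–Macaulay curve $\operatorname{Spec} S/(y_2,\dots,y_n)$, the colength of a function is a positive linear combination of its orders along the branches. For general $\lambda$, the order of $f+\lambda g^3$ along each branch is at most that of $g^3$. We may thus assume

$$\ell\big(S/(f,y_2,\dots,y_n)\big)\le3L\,\ell(S/J).$$

Put $\Sigma=S/(y_3,\dots,y_n)$, $R=\Sigma/(f)$ and $M=\operatorname{coker}(\varphi\otimes\Sigma)$. Then $R$ is Cohen–Macaulay of dimension one, and $M$ is a maximal Cohen–Macaulay module, generically free of rank $\kappa$.

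By the standard description of morphisms of matrix factorizations, $E\otimes\Sigma$ has the same homology as the periodic complex $\operatorname{Hom}_R(F\otimes R,M)$. In particular, $H_0(E\otimes\Sigma)$ is a quotient of $\operatorname{End}_R(M)$ killed by $y_2^L$. The module $\operatorname{End}_R(M)$ is Cohen–Macaulay of rank $\kappa^2$. Hence

$$\ell\,H_0(E\otimes\Sigma)\le\kappa^2\,\ell(R/y_2^LR)\le3L^2\kappa^2\,\ell(S/J).$$

The Euler characteristic $\ell H_0-\ell H_1$ of $\operatorname{Hom}_R(F\otimes R,-)$ is additive on finite $R$-modules. It vanishes on $R$, where the complex is exact, and on modules of finite length. There is an injection $R^\kappa\to M$ with cokernel of finite length, so it vanishes on $M$. Thus $H_1(E\otimes\Sigma)$ has the same length as $H_0(E\otimes\Sigma)$.

Reducing modulo each of $y_1,y_2$ at most doubles the total length of homology. Half of the resulting total is $\ell\,H_0(E/JE)$. This proves the lemma. ∎

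Take $t=\lceil n^{3/2}\rceil$, so that $L=nt+n-1=O(n^{5/2})$. Let $P(x)=T_{n-1}(1-2x/L)$. Then $\|P\|_L\le L$, and $P(-j)>0$ for $j\ge0$. Since $(t-n)/L=n^{-1}(1-O(n^{-1/2}))$,

$$P(n-t)=\cosh\Big(2(n-1)\operatorname{arsinh}\sqrt{(t-n)/L}\Big)\ge c_1e^{2\sqrt n}$$

for an absolute constant $c_1>0$. Proposition 4.1 and Lemma 5.1 give $12L^3\kappa^2\ge c_1e^{2\sqrt n}$. This proves part (2). ∎

### Proof of the Corollary

For (1), pass to the cone as in the proof of Theorem B.

For (2), take a minimal complex and reduce its grading modulo $2$. It is contractible on the punctured spectrum. Its even and odd ranks therefore agree, and it is an isolated factorization of $0$.

For (3), use the minimal Hirsch–Brown model [AP]. This is a free differential graded $\mathbb Q[x_1,\dots,x_n]$-module of rank $\dim H^*(X;\mathbb Q)$, with $\deg x_i=2$. Its differential vanishes modulo $(x)$. Its cohomology is $H_G^*(X;\mathbb Q)$, which is nonzero and finite-dimensional.

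Complete at $(x)$ and reduce the grading modulo $2$. An exact periodic complex of finite free modules over a regular local ring is contractible, because its syzygies are free. So we again have an isolated factorization of $0$. ∎

## 6. Ulrich bundles

Let $\mathcal E$ be an Ulrich bundle of rank $\kappa$ on a smooth hypersurface $X\subset\mathbb P^{\nu+1}$ of degree $d$. We may assume the field is algebraically closed. Put $r=d\kappa$.

We use two standard properties [Be]. First, $\mathcal E$ is the cokernel of an injection $\mathcal O(-1)^r\to\mathcal O^r$ on $\mathbb P^{\nu+1}$. Second, for the projection $\pi:X\to\mathbb P^\nu$ from a point outside $X$,

$$\pi_*\mathcal E=\mathcal O^r,\qquad\pi_*\mathcal O_X=\bigoplus_{j=0}^{d-1}\mathcal O(-j).$$

Theorem C is trivial for $\nu\le2$. If $\nu$ is even, restrict to a smooth hyperplane section. This preserves the Ulrich property and the asserted bound. So assume $\nu=2a+1$ with $a\ge1$. We must show that $\kappa\ge2^a$.

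### 6.1. An identity of Euler characteristics

The matrix factorization of $\mathcal E$ gives an exact complex on $X$,

$$\cdots\to\mathcal O_X(-1)^r\to\mathcal O_X^r\to\mathcal O_X(d-1)^r\to\mathcal O_X(d)^r\to\cdots .$$

Apply $\pi_*\mathcal Hom(-,\mathcal E)$. With

$$z_{2i}=id,\qquad z_{2i-1}=id-1,$$

we obtain exact sequences of bundles on $\mathbb P^\nu$:

$$0\to\mathcal K_i\to\mathcal O(-z_i)^{r^2}\to\mathcal K_{i-1}\to0. \tag{5}$$

Here $\mathcal K_0=\pi_*\mathcal End(\mathcal E)$ and $\mathcal K_{i+2}=\mathcal K_i(-d)$.

A polynomial $P$ of degree at most $\nu$ defines a homomorphism $\langle-,P\rangle$ on $K_0(\mathbb P^\nu)$ by $\langle\mathcal O(-j),P\rangle=P(j)$. If $P$ is the polynomial of a supernatural bundle $\mathcal G$, this homomorphism is $\chi(-\otimes\mathcal G)$. For $0\le m\le\nu$ put

$$c_i(m)=\Big\langle\mathcal K_i,\ \prod_{l=1}^m(z_{i+l}-x)\Big\rangle,\qquad s_m=c_0(m)+c_1(m).$$

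The number $c_i(m)$ depends only on $m$ and the parity of $i$. Also $s_0=r^2$.

By (5), $\langle\mathcal K_{i-1},P\rangle=-\langle\mathcal K_i,P\rangle$ whenever $P(z_i)=0$. Hence for $m\ge1$,

$$s_m=c_i(m)+c_{i-1}(m)=(z_{i+m}-z_i)\,c_i(m-1).$$

Use this for $i=0,1$, together with $z_m+z_{m+1}-z_1=md$. We get

$$s_{m-1}=\frac{s_m}{z_m}\cdot\frac{md}{z_{m+1}-z_1}.$$

Put $\epsilon=2/d$. The last fraction equals $d$ for $m=1$ and equals $2$ for even $m$. For $m=2i+1$ it equals $2(2i+1)/(2i+\epsilon)$. Therefore

$$r^2=\frac{d\,4^a}{u(\epsilon)}\cdot\frac{s_\nu}{z_1\cdots z_\nu},\qquad u(\epsilon)=\prod_{i=1}^a\frac{2i+\epsilon}{2i+1}. \tag{6}$$

### 6.2. The identity and the trace

**Lemma 6.1.** *Both $c_0(\nu)$ and $c_1(\nu)$ are at least $\sum_{j=0}^{d-1}\prod_{m=1}^\nu(z_m-j)$.*

*Proof.* Let $\mathcal G$ have roots $z_1,\dots,z_\nu$. By (5),

$$H^i(\mathcal K_0\otimes\mathcal G)\cong H^{i+\nu}(\mathcal K_\nu\otimes\mathcal G),$$

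which vanishes for $i>0$. So $c_0(\nu)=h^0(\mathcal K_0\otimes\mathcal G)$. The identity of $\mathcal E$ gives an injection $\pi_*\mathcal O_X\to\mathcal K_0$, and the first bound follows.

Now let $\mathcal G$ have roots $z_2,\dots,z_{\nu+1}$. The same argument gives $c_1(\nu)=h^\nu(\mathcal K_{\nu+1}\otimes\mathcal G)$. Since $\nu+1$ is even, the trace gives a surjection $\mathcal K_{\nu+1}\to(\pi_*\mathcal O_X)(-z_{\nu+1})$, in every characteristic. Its target is $\bigoplus_{j=0}^{d-1}\mathcal O(j-z_{\nu+2})$. Top cohomology is right exact, so

$$c_1(\nu)\ge\sum_{j=0}^{d-1}\prod_{l=2}^{\nu+1}(z_{\nu+2}-z_l-j).$$

Finally, $z_{\nu+2}-z_{\nu+2-m}=z_m$ because $\nu$ is odd. ∎

Put $g(j)=\prod_{m=1}^\nu(1-j/z_m)$, so that $g(0)=1$ and $g(d-1)=0$. Equation (6) and Lemma 6.1 give

$$\kappa^2\ge4^a\,\theta,\qquad\theta=\frac{\epsilon}{u(\epsilon)}\sum_{j=0}^{d-2}g(j). \tag{7}$$

For quadrics, $\theta=1$. It remains to estimate $\theta$ uniformly in $d$.

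### 6.3. An elementary estimate

Write $\mathsf H_a=\sum_{i=1}^a1/i$, and put

$$D_0=1+\mathsf H_a+\mathsf H_{a+1},\qquad\gamma_a=\frac2{D_0\,u(0)}=\frac{2}{D_0}\prod_{i=1}^a\frac{2i+1}{2i}.$$

**Lemma 6.2.** *For every $d\ge2$ we have $\theta\ge\min(1,\gamma_a)$.*

*Proof.* For $0\le j\le d-3$, telescoping gives

$$(d-2-j)\Big(\frac{g(j)}{g(j+1)}-1\Big)=\sum_{m=1}^\nu\prod_{l=2}^m\frac{z_{l-1}-j}{z_l-1-j}.$$

Each factor on the right is nonincreasing in $j$. Write $D-1$ for the value of the right side at $j=0$. Then

$$(d-2-j)g(j)-(d-3-j)g(j+1)\le D\,g(j+1).$$

Summing gives $d-2\le D\sum_{j=1}^{d-2}g(j)$. Thus

$$\epsilon\sum_{j=0}^{d-2}g(j)\ge\epsilon+\frac{2(1-\epsilon)}D. \tag{8}$$

Put $p_i=\prod_{l=1}^i\frac l{l+1-\epsilon}\le1$. Let $w_i=2$ for $i<a$, and $w_a=1$. Substituting the values of $z_l$ gives

$$D=3+\sum_{i=1}^aw_ip_i,\qquad D_0=3+\sum_{i=1}^a\frac{w_i}{i+1}.$$

Set $Y_i=\mathsf H_{i+1}-1$ and $Q_i=(i+1)p_i=\prod_{l=1}^i(1-\frac\epsilon{l+1})^{-1}$. We have $1-Q_i^{-1}\le\epsilon Y_i$ and $Q_i-Q_{i-1}=\epsilon p_i$. Hence

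$$p_i-\frac1{i+1}\le\epsilon Y_ip_i,\qquad p_i-\frac1{i+1}=\frac\epsilon{i+1}\sum_{l=1}^ip_l.$$

Add these two relations, multiply by $w_i$, and sum over $i$. Since $w_i\le w_l$ for $i\ge l$,

$$2(D-D_0)\le\epsilon\sum_{l=1}^aw_lp_l\Big(Y_a+\frac1{l+1}\Big)\le\epsilon\big((D-3)Y_a+2Y_a\big)\le\epsilon DY_a .$$

So $2/D\ge(2-\epsilon Y_a)/D_0$. Insert this in (8) and use $D_0-Y_a=2+\mathsf H_a$. We obtain

$$\epsilon\sum_{j=0}^{d-2}g(j)\ge\epsilon^2+\frac2{D_0}\,\omega,\qquad\omega=(1-\epsilon)\Big(1+\epsilon+\frac{\epsilon\mathsf H_a}2\Big)\ge0. \tag{9}$$

The polynomial $u$ has nonnegative coefficients, with $u(1)=1$ and $u'(0)=u(0)\mathsf H_a/2$. Bounding $\epsilon^i$ by $\epsilon^2$ for $i\ge2$ gives

$$u(\epsilon)\le\epsilon^2+u(0)\,\omega. \tag{10}$$

Dividing (9) by (10) proves the lemma. ∎

### Proof of Theorem C

Since $\kappa$ is an integer, (7) and Lemma 6.2 reduce the theorem to the inequality $\gamma_a>(1-2^{-a})^2$. Direct evaluation gives:

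| $a$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|
| $\gamma_a\ge$ | .857 | .865 | .889 | .917 | .944 | .970 | .995 | 1.019 |
| $(1-2^{-a})^2\le$ | .250 | .563 | .766 | .879 | .939 | .969 | .985 | .993 |

For $a\ge8$ we have $D_0>4$, and passing from $a$ to $a+1$ increases $D_0$ by less than $2/(a+1)$. So $D_0$ grows by a factor less than $(2a+3)/(2a+2)$. Hence $\gamma_{a+1}>\gamma_a>1$ for all $a\ge8$. ∎
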